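\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage[margin=1.1in]{geometry}
\usepackage{times}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}

\renewcommand{\vec}[1]{\mathbf{#1}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\e}{\mathrm{e}}

\begin{document}

\title{Variable Version Lov\'asz Local Lemma:\\ How Far Beyond Shearer's Bound?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
He, Li, Liu, Wang and Xia characterized the region in which the variable version of the Lov\'asz Local Lemma (variable-LLL) holds, and showed that it is usually larger than Shearer's region. We determine how much larger it can be. For dependency degree at most $\Delta$, the largest ratio between the two boundaries is $(\e+o(1))\ln\Delta$. The lower bound comes from a new local lemma for variables shared by two events. For instance, with one variable on each edge of $K_n$ and one event at each vertex, the threshold is $(1+o(1))(\ln n)/n$, while Shearer's bound is $1/n$.

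We then show that the larger region is not an algorithmic one, contrary to two conjectures from Szegedy's survey. The Moser--Tardos algorithm can take exponential time even a factor $(\frac12-o(1))\ln\Delta$ below the variable-LLL boundary, and this order is optimal. Unless $\mathrm{P}=\mathrm{NP}$, no polynomial-time algorithm reaches the boundary, even for bounded degree and a small constant slack. Finally, approximating the boundary within a small constant factor is $\Pi_2^p$-complete.
\end{abstract}

\section{Introduction}
The Lov\'asz Local Lemma (LLL) \cite{EL} gives conditions under which bad events $A_1,\dots,A_n$ can all be avoided. In its abstract version one knows a dependency graph $G$, meaning that each event is independent of the family of its non-neighbors, together with bounds $\Pr(A_i)\le p_i$. The \emph{abstract interior} $\I_a(G)$ consists of the vectors $\vec p\in[0,\infty)^n$ for which this information forces $\Pr(\cap_i\overline{A_i})>0$. There are a classical sufficient condition and an exact one.

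\begin{theorem}[\cite{Spencer}]\label{thm:lll}
If some $x_1,\dots,x_n\in(0,1)$ satisfy $p_i\le x_i\prod_{k\in\N(i)}(1-x_k)$ for all $i$, then $\vec p\in\I_a(G)$.
\end{theorem}

\begin{theorem}[\cite{Shearer}]\label{thm:shearer}
Let $\Phi(G,\vec p)=\sum_{T}\prod_{i\in T}(-p_i)$, where $T$ ranges over the independent sets of $G$. Then $\vec p\in\I_a(G)$ if and only if $\Phi(G',\vec p)>0$ for every induced subgraph $G'$ of $G$.
\end{theorem}

In most applications the events are functions of independent variables $X_1,\dots,X_m$. Such a system \emph{conforms with} a bigraph $H=([n],[m],E)$ if each $A_i$ is determined by the $X_j$ with $(i,j)\in E$. The \emph{interior} $\I(H)$ is the set of $\vec p\in[0,\infty)^n$ such that every conforming system with $\Pr(A_i)\le p_i$ is avoided with positive probability. Joining the events that share a variable gives the \emph{base graph} $G_H$, and $\I_a(G_H)\subseteq\I(H)$. He, Li, Liu, Wang and Xia described $\I(H)$ by a finite program. We use their criterion in the following form.

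\begin{theorem}[\cite{HLLWX}]\label{thm:discrete}
Let $d_j$ be the degree of the variable $j$ in $H$. Then $\vec p\notin\I(H)$ if and only if there is a conforming system in which each $X_j$ takes at most $d_j$ values, $\Pr(A_i)\le p_i$ for all $i$, and every assignment lies in some $A_i$.
\end{theorem}

They computed the boundary of $\I(H)$ for trees and cycles, and proved that $\I(H)\ne\I_a(G_H)$ whenever $G_H$ is not chordal. Their work leaves two problems, which are the subject of this paper.
\begin{enumerate}
\item Size problem: how far can $\I(H)$ extend beyond Shearer's bound? The gaps computed so far are small, and to our knowledge it was open whether the two boundaries always agree up to a constant factor.
\item Construction problem: can an assignment avoiding all events be found efficiently throughout $\I(H)$? For the Moser--Tardos algorithm, this question is a stated motivation of \cite{HLLWX}. Two conjectures from Szegedy's survey \cite{Szegedy}, as recorded in \cite{HLS}, predict a positive answer for the region determined by the base graph. The weaker one says that some efficient algorithm exists. The stronger one says that the Moser--Tardos algorithm is such an algorithm.
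\end{enumerate}

\subsection{Related Work}
Moser and Tardos \cite{MT} made Theorem~\ref{thm:lll} constructive in the variable setting. Their algorithm samples all variables and, while some event holds, resamples the variables of one such event. Kolipaka and Szegedy \cite{KS} proved that it makes $O(n/\epsilon)$ resamplings in expectation if $(1+\epsilon)\vec p\in\I_a(G_H)$, however the events are selected. They also found the first gap, on the $4$-cycle. Harris \cite{Harris} gave a criterion that can exceed Shearer's but needs more information than $H$ and $\vec p$.

The closest later work is by He, Li and Sun \cite{HLS}. They showed that the algorithm stays efficient somewhat beyond Shearer's bound on every non-chordal graph. They also obtained explicit gaps on lattices, such as $1.858\times10^{-22}$ on the square lattice. For the quantum LLL there is no gap at all \cite{HLSZ}. Gao, He and Jiang \cite{GHJ} recently found satisfiable 3-CNF formulas on which the Moser--Tardos algorithm is slow. The construction problem asks for more, because satisfiability has to follow from $H$ and $\vec p$ alone.

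When each event has two variables, variable-LLL is the density Tur\'an problem \cite{BSTT,CN}. Our local lemma concerns the dual case, in which each variable lies in two events. That case has been studied in distributed computing under the condition $p<2^{-\Delta}$ \cite{BMU}.

Exact membership is \#P-hard for both regions \cite{HSV,HLLWX}. The proof in \cite{HLLWX} uses exponential precision and an event depending on all variables. For bounded degree and fixed relative precision, membership in Shearer's region can be tested in subexponential time \cite{HSV}, and in polynomial time for uniform vectors \cite{AKZ}.

\section*{Notation}
\begin{itemize}
\item $\N(v)$: the neighborhood of $v$. For a set $R$, $\N(R)=\cup_{v\in R}\N(v)$, which may meet $R$.
\item $\vec 1$: the all-ones vector. $\Pr(\A)$: the vector of probabilities of a system $\A$.
\item $\lambda(H,\vec p)$ and $\lambda_a(H,\vec p)$: for a positive vector $\vec p$, the suprema of the $\lambda$ with $\lambda\vec p\in\I(H)$ and with $\lambda\vec p\in\I_a(G_H)$, respectively.
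\item $H[G]$: the bigraph with an event for each vertex of $G$ and a variable for each edge, joined by incidence. Its base graph is $G$.
\item The \emph{dependency degree} of $H$ is the maximum degree of $G_H$.
\item A system $\A$ conforming with $H$ has \emph{slack} $\lambda$ if $\lambda\Pr(\A)\in\I(H)$.
\end{itemize}
Bigraphs have no isolated vertices. A tuple of independent variables may be bundled into one variable, and any variable may be regarded as a function of a uniform point of $[0,1]$.

\section{Results and Discussion}
Call $H$ \emph{saturated} if the events of every clique of $G_H$ have a common variable. For example, $H[G]$ is saturated when $G$ is triangle-free. If $H$ is saturated, every system in which only neighbors in $G_H$ share variables conforms with $H$ after bundling. Thus $\I(H)$ is the region $\I_v(G_H)$ of \cite{HLS}, for which the two conjectures are stated. Our extremal examples and counterexamples are saturated, so they serve for both formulations of variable-LLL.

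\paragraph{The largest possible gap}
Let $\Gamma(\Delta)$ be the supremum of $\lambda(H,\vec p)/\lambda_a(H,\vec p)$ over all positive $\vec p$ and all $H$ of dependency degree at most $\Delta$. Our main theorem solves the size problem, including the leading constant.

\begin{restatable}{theorem}{gapthm}\label{thm:gap}
$\e\ln\Delta-O(\ln\ln\Delta)\le\Gamma(\Delta)\le\e\ln(\Delta+1)+7$. The lower bound is attained with $\vec p=\vec 1$ and $H=H[G]$ for a bipartite graph $G$.
\end{restatable}

\paragraph{A local lemma with a logarithmic gain}
A \emph{$(\Delta,D)$-partition} of a graph is a partition of its vertices into \emph{blocks} such that, for each block $R$, the set $\N(R)$ has at most $\Delta$ vertices and meets at most $D$ blocks. One example is the \emph{$b$-blow-up} of a graph of maximum degree $D$, in which vertices become independent sets of size $b$ and edges become complete bipartite graphs. It has a $(Db,D)$-partition.

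\begin{restatable}{theorem}{blockthm}\label{thm:block}
Let $\Delta$ exceed a suitable absolute constant, and let $G$ have a $(\Delta,D)$-partition. If
\[0\le\Delta p\le\ln(\Delta/D)-9\ln\ln\Delta,\]
then $p\vec 1\in\I(H[G])$.
\end{restatable}

The condition is local and does not limit the number of events. Conversely, a vertex of degree $d\ge3$ forces $p\le(\ln d)/d$, by Lemma~\ref{le:star} below. Hence
\[\lambda(H[G],\vec 1)=(1+o(1))\frac{\ln\Delta}{\Delta}\]
whenever $D=\Delta^{o(1)}$ and $G$ has maximum degree $(1-o(1))\Delta$. This determines the symmetric boundary asymptotically for complete graphs, for $K_{n,n}$, and for large blow-ups of all graphs of bounded degree.

\paragraph{The limit of resampling}
By Theorem~\ref{thm:gap} and \cite{KS}, slack $(1+\epsilon)(\e\ln(\Delta+1)+7)$ always makes the Moser--Tardos algorithm efficient. Slack of this order is also necessary.

\begin{restatable}{theorem}{mtthm}\label{thm:mt}
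For every large even $\Delta$ there are systems with arbitrarily many events $n$, conforming with saturated bigraphs of dependency degree $\Delta$ and having slack $\frac12\ln\Delta-5\ln\ln\Delta$, on which the Moser--Tardos algorithm makes $2^{\Omega(n/\Delta)}$ resamplings in expectation. Here the algorithm always selects the violated event of least index.
\end{restatable}

As in \cite{MT,KS,HLS}, efficiency of the algorithm means efficiency under an arbitrary selection rule. So the stronger conjecture is false, and it remains false with any constant slack.

\paragraph{Hardness inside the interior}
The weaker conjecture fails as well, unless NP is easy.

\begin{restatable}{theorem}{searchthm}\label{thm:search}
There are constants $\epsilon>0$ and $\Delta$ for which the following task is NP-hard. The input is a system, given by tables of bounded size, that conforms with a saturated bigraph of dependency degree at most $\Delta$ and is promised to have slack $1+\epsilon$. The task is to find an assignment avoiding all events.
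\end{restatable}

The criterion of Theorem~\ref{thm:discrete} asks whether \emph{some} system covers \emph{all} assignments. Our last result shows that neither quantifier can be removed, even approximately, unless the polynomial hierarchy collapses.

\begin{restatable}{theorem}{decidethm}\label{thm:decide}
There are constants $\epsilon>0$ and $\Delta$ for which the following promise problem is $\Pi_2^p$-complete. Given a saturated $H$ of dependency degree at most $\Delta$ and a rational $\vec p$, accept if $(1+\epsilon)\vec p\in\I(H)$ and reject if $\vec p\notin\I(H)$.
\end{restatable}

The constant $\epsilon$ comes from a compactness argument and is not explicit. We do not know whether some algorithm other than resampling succeeds for all degrees once the slack exceeds a large absolute constant.

\section{A Local Lemma for Blocks}
This section proves Theorem~\ref{thm:block}. In the usual proof of LLL, avoiding the neighbors of an event is allowed to raise its probability by a factor of about $\e^{\Delta p}$. This can really happen. We show that within one block it happens, in effect, to only polylogarithmically many events, so it pays to add many events of a block at once.

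Throughout the section, $\Delta$ is large and $\ell=\ln\Delta$. By Theorem~\ref{thm:discrete} we may assume that each variable takes finitely many values, all with positive probability.

\subsection{Two Tools}
The first lemma says that avoiding one event has little effect on most of its variables. It rests on an entropy inequality familiar from parallel repetition \cite{Raz,Hol}.

\begin{lemma}\label{le:influence}
Let $A$ be an event of probability $q<1$ determined by independent variables $W_1,\dots,W_r$. Let $t_j$ be the total variation distance between the law of $W_j$ and its law given $\overline A$. Then
\[\|\vec t\|_2\le\sqrt{2\ell}\,\Big(\ln\frac1{1-q}+\frac1\Delta\Big).\]
\end{lemma}
\begin{proof}
Assume $q>0$, and let $B$ be $A$ or $\overline A$. The law of $(W_1,\dots,W_r)$ given $B$ has relative entropy $\ln(1/\Pr(B))$ with respect to the product law. This is at least the sum of the relative entropies of the marginals. By Pinsker's inequality, the squared total variation distances of the marginals sum to at most $\frac12\ln(1/\Pr(B))$.

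Put $L=\ln\frac1{1-q}\ge q$. If $q\ge\frac12$, the choice $B=\overline A$ gives $\|\vec t\|_2\le\sqrt{L/2}\le L$.

If $q<\frac12$, take $B=A$ and let $t'_j$ be the corresponding distances. The law of $W_j$ is the mixture of its two conditional laws, so $(1-q)t_j=qt'_j$. Hence $\|\vec t\|_2\le q\sqrt{2\ln(1/q)}$. This function increases on $(0,\frac12)$, so it is at most $\sqrt{2\ell}\max\{q,1/\Delta\}$.
\end{proof}

The second lemma is a form of the density-restoring partition used in communication complexity and cryptography \cite{GPW,CDGS}. For a set $J$ of indices, write $W_J=(W_j)_{j\in J}$.

\begin{lemma}\label{le:pieces}
Any event $A$ determined by independent variables $W_1,\dots,W_r$ is a disjoint union of a \emph{remainder} of probability at most $\Delta^{-2}$ and of \emph{pieces} with the following property. Each piece $B$ has a \emph{core} $C\subseteq[r]$ with $|C|\le3\ell$ such that $\Pr(B\mid W_J)\le2^{|J|}\Pr(B)$ for all $J\subseteq[r]\setminus C$.
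\end{lemma}
\begin{proof}
Start with $A'=A$. While $\Pr(A')>\Delta^{-2}$, choose a set $C$, possibly empty, and values $\alpha$ that maximize $2^{-|C|}\Pr(A'\mid W_C=\alpha)$. Comparison with the empty set gives $2^{-|C|}>\Delta^{-2}$, so $|C|\le3\ell$. Let $B=A'\cap\{W_C=\alpha\}$. For $J$ disjoint from $C$, maximality gives
\[\Pr(B\mid W_J=\beta)=\Pr(W_C=\alpha)\,\Pr(A'\mid W_C=\alpha,W_J=\beta)\le2^{|J|}\Pr(B).\]
Remove $B$ from $A'$ and repeat. The process stops because $B\neq\emptyset$ and the space is finite.
\end{proof}

\subsection{Adding Many Events at Once}
Fix $G$, its partition and $p$ as in Theorem~\ref{thm:block}. Let each $A_v$ be determined by the edge variables $X_{uv}$ with $u\in\N(v)$, and let $\Pr(A_v)\le p$. For a vertex set $S$, put $F_S=\cap_{u\in S}\overline{A_u}$ and $Z(S)=\Pr(F_S)$. Define $M=\Delta/(D\ell^8)$. The hypothesis on $p$ gives
\begin{equation}\label{eq:param}
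p\le\ell/\Delta,\qquad pM\le\ell^{-7},\qquad M\ge\ell\,\e^{\Delta p}.
\end{equation}

\begin{definition}[Stable set]
A vertex set $S$ is \emph{stable} if $Z(S)>0$ and $Z(S\setminus\N(R))\le MZ(S)$ for every block $R$.
\end{definition}

Suppose that $S$ is stable and $u\in R\setminus S$. Then $A_u$ is independent of $F_{S\setminus\N(R)}$, so $\Pr(A_u\cap F_S)\le pMZ(S)$. Therefore
\begin{equation}\label{eq:single}
Z(S\cup\{u\})\ge(1-\ell^{-7})Z(S).
\end{equation}
This estimate is too weak to be used $\Delta$ times, but it is good enough for the few vertices of a core. The next lemma is the key step.

\begin{lemma}\label{le:step}
Suppose that all subsets of $S$ are stable. Let $R$ be a block, and let $Q\subseteq R\setminus S$ with $|Q|\le\Delta$. Then
\[\Pr\big(\cup_{v\in Q}A_v\mid F_S\big)\le\e^{3/\ell}p|Q|+\frac4{D\ell^2}.\]
\end{lemma}
\begin{proof}
Let $U=S\cap\N(R)$ and $Z'=Z(S\setminus U)$. Then $|U|\le\Delta$ and $Z'\le MZ(S)$. Let $Y$ consist of the variables on edges with no endpoint in $Q$. We have three facts:
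\begin{enumerate}
\item $F_{S\setminus U}$ is determined by $Y$.
\item The variables at a vertex $v\in Q$ are independent of $Y$.
\item Given $Y=y$, the events $A_u$ with $u\in U$ depend on disjoint sets of variables, namely the sets $\{X_{uv}:v\in Q\cap\N(u)\}$.
\end{enumerate}
Write $q_u(y)=\Pr(A_u\mid Y=y)$. Call $y$ \emph{regular} if it implies $F_{S\setminus U}$ and $\prod_{u\in U}(1-q_u(y))\ge1/\Delta$.

Fix a regular $y$. For adjacent $u\in U$ and $v\in Q$, let $f_{uv}$ be the density of $X_{uv}$ given $Y=y$ and $\overline{A_u}$, relative to its original law. Let $t_{uv}=\E(f_{uv}-1)_+$ be the total variation distance between these laws, and put $t_{uv}=0$ for non-adjacent pairs. Set $\tau_v=\sum_{u\in U}t_{uv}$. By the triangle inequality and Lemma~\ref{le:influence},
\[\Big(\sum_{v\in Q}\tau_v^2\Big)^{1/2}\le\sqrt{2\ell}\sum_{u\in U}\Big(\ln\frac1{1-q_u(y)}+\frac1\Delta\Big)\le\sqrt{2\ell}\,(\ell+1).\]
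Call $v$ \emph{exceptional for $y$} if $\tau_v>1/\ell$. At most $3\ell^5$ vertices are exceptional for $y$.

Decompose each $A_v$ with $v\in Q$ by Lemma~\ref{le:pieces}, and regard its cores as subsets of $\N(v)$. This decomposition does not depend on $y$. The event $F_S\cap\bigcup_{v\in Q}A_v$ is covered by four cases. In each case we bound the probability that it occurs together with $F_S$.

\textbf{Case 1}: $Y$ is not regular. By facts 1 and 3, the probability is at most $Z'/\Delta$.

\textbf{Case 2}: the remainder of some $A_v$ occurs. By facts 1 and 2, the probability is at most $|Q|\Delta^{-2}Z'\le Z'/\Delta$.

\textbf{Case 3}: $Y$ is regular and $A_v$ occurs for some $v$ exceptional for $Y$. By facts 1 and 2, the probability is at most $3\ell^5pZ'\le3\ell^6Z'/\Delta$.

\textbf{Case 4}: $Y$ is regular and a piece of $A_v$ occurs for some $v$ not exceptional for $Y$. Fix $v$ and a piece $B$ with core $C$. Let $y$ be a regular value for which $v$ is not exceptional, and put $U'=(U\cap\N(v))\setminus C$. Given $Y=y$ and $F_{U\setminus C}$, the variables at $v$ are independent, by fact 3. Those indexed by $u\in U'$ have densities $f_{uv}$, and the others keep their original laws. Using $f\le1+(f-1)_+$ and then Lemma~\ref{le:pieces}, we get
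\begin{align*}
\Pr(B\mid Y=y,F_{U\setminus C})&=\E\Big[1_B\prod_{u\in U'}f_{uv}\Big]\le\sum_{J\subseteq U'}\E\Big[1_B\prod_{u\in J}(f_{uv}-1)_+\Big]\\
&\le\Pr(B)\prod_{u\in U'}(1+2t_{uv})\le\e^{2/\ell}\,\Pr(B).
\end{align*}
Multiply by $\Pr(Y=y,F_{U\setminus C})$ and sum over these $y$. Each of them implies $F_{S\setminus U}$, and $C\cap S\subseteq U$, so the weights sum to at most $Z(S\setminus C)$. By at most $3\ell$ applications of (\ref{eq:single}), $Z(S\setminus C)\le\e^{1/\ell}Z(S)$. Since $F_S\subseteq F_{U\setminus C}$, the piece $B$ contributes at most $\e^{3/\ell}\Pr(B)Z(S)$. All pieces together contribute at most $\e^{3/\ell}p|Q|Z(S)$.

The first three cases total at most $4\ell^6MZ(S)/\Delta=4Z(S)/(D\ell^2)$, and the lemma follows.
\end{proof}

\blockthm*
\begin{proof}
We show by induction on $|S|$ that every vertex set $S$ is stable.

\textbf{Basis}: the empty set is stable because $M\ge1$.

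\textbf{Induction}: let $S\neq\emptyset$, and suppose that its proper subsets are stable. Then $Z(S)>0$ by (\ref{eq:single}). Fix a block $R$. Split $S\cap\N(R)$ into nonempty sets $Q_1,\dots,Q_r$, each inside one block and of size at most $\lceil\Delta/\ell^2\rceil$. This is possible with $r\le D+\ell^2$. Add these sets to $S\setminus\N(R)$ one after another. Lemma~\ref{le:step} applies each time and gives
\[Z(S)\ge Z(S\setminus\N(R))\prod_{k=1}^r(1-x_k),\qquad x_k=\e^{3/\ell}p|Q_k|+\frac4{D\ell^2}\le\frac2\ell.\]
As $\Delta p\le\ell$, we have $\sum_kx_k\le\e^{3/\ell}\Delta p+8\le\Delta p+12$, and hence $\sum_kx_k^2\le3$. Since $1-x\ge\e^{-x-x^2}$ on $[0,\frac12]$, the product is at least $\e^{-\Delta p-15}$. By (\ref{eq:param}) this is at least $1/M$ for large $\Delta$, so $S$ is stable.

In particular $Z(V(G))>0$.
\end{proof}

\section{Size of the Gap}
We first bound the gap from above. The only obstruction we need is a star, which is the simplest case of the tree construction in \cite{HLLWX}. Neighborhoods in the next two lemmas are taken in $G_H$.

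\begin{lemma}\label{le:star}
If $\vec q\in\I(H)$, then $q_i<\prod_{k\in\N(i)}(1-q_k)\le\exp(-\sum_{k\in\N(i)}q_k)$ for every $i$.
\end{lemma}
\begin{proof}
All entries of $\vec q$ are less than $1$. For each $k\in\N(i)$, bundle an independent uniform $W_k\in[0,1]$ into a variable shared by $i$ and $k$. Let $A_k=\{W_k<q_k\}$, let $A_i$ be the event that none of these occurs, and let all other events be empty. This system conforms with $H$ and covers the space, so $\Pr(A_i)>q_i$.
\end{proof}

Deep inside $\I(H)$, an event therefore has either a light neighborhood or a tiny probability. Theorem~\ref{thm:lll} can handle both kinds at once.

\begin{lemma}\label{le:upper}
Let $H$ have dependency degree at most $\Delta$, and let $\lambda=\e\ln(\Delta+1)+7$. If $\lambda\vec p\in\I(H)$, then $\vec p\in\I_a(G_H)$.
\end{lemma}
\begin{proof}
Put $s_i=\sum_{k\in\N(i)}p_k$. Lemma~\ref{le:star} gives $p_i\le\e^{-\lambda s_i}/\lambda\le1/\lambda$. Let
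\[y_i=\e p_i+\frac1{\lambda(\Delta+1)},\qquad x_i=\frac{y_i}{1+y_i},\qquad\sigma_i=\e s_i+\frac{\e+1}\lambda.\]
Then $y_i+\sum_{k\in\N(i)}y_k\le\sigma_i$, so $x_i\prod_{k\in\N(i)}(1-x_k)\ge y_i\e^{-\sigma_i}$. By Theorem~\ref{thm:lll}, it suffices to show that $p_i\e^{\sigma_i}\le y_i$.

This is clear if $\sigma_i\le1$. If $\sigma_i>1$, then
\[\sigma_i-\lambda s_i=\Big(1-\frac\lambda\e\Big)\sigma_i+\frac{\e+1}\e\le\frac{2\e+1-\lambda}\e\le-\ln(\Delta+1).\]
Hence $p_i\e^{\sigma_i}\le1/(\lambda(\Delta+1))\le y_i$.
\end{proof}

For the lower bound we need a graph that has a good partition and for which Shearer's bound is as small as the degree allows. A blow-up of a deep tree has both properties.

\begin{lemma}\label{le:tree}
For $d\ge2$ and $b\ge1$, let $G$ be the $b$-blow-up of a complete $d$-ary tree $T$ of sufficiently large height. Then $\lambda_a(H[G],\vec 1)\le(1+O(1/d))/(\e db)$.
\end{lemma}
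\begin{proof}
Let $p>0$ with $p\vec 1\in\I_a(G)$, and put $P=1-(1-p)^b$. For an induced subgraph $T'$ of $T$ with blow-up $G'$, group the independent sets of $G'$ by the blocks they meet. This gives $\Phi(T',P\vec 1)=\Phi(G',p\vec 1)$, which is positive by Theorem~\ref{thm:shearer}.

Let $z_j>0$ be this value for a complete subtree of height $j$, and put $z_{-1}=z_{-2}=1$. Deleting the root gives $z_j=z_{j-1}^d-Pz_{j-2}^{d^2}$. So the numbers $q_j=1-z_j/z_{j-1}^d$ lie in $(0,1)$ and satisfy $q_0=P$ and
\[q_j=\frac P{(1-q_{j-1})^d}\ge\e dP\,q_{j-1},\]
because $x(1-x)^d\le1/(\e d)$. If $P\ge1/(\e(d-1))$, then $q_j$ grows by a factor at least $d/(d-1)$ at each step and exceeds $1$ at a height depending only on $d$. Hence $P<1/(\e(d-1))$, and $bp\le-\ln(1-P)\le(1+O(1/d))/(\e d)$.
\end{proof}

\gapthm*
\begin{proof}
The upper bound is Lemma~\ref{le:upper}. For the lower bound, take $G$ from Lemma~\ref{le:tree} with $d=\lceil\ln\Delta\rceil$ and $b=\lfloor\Delta/(d+1)\rfloor$. It is bipartite and has a $(\Delta,d+1)$-partition. For large $\Delta$, Theorem~\ref{thm:block} and Lemma~\ref{le:tree} give
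\[\lambda(H[G],\vec 1)\ge\frac{\ln\Delta-11\ln\ln\Delta}\Delta,\qquad\lambda_a(H[G],\vec 1)\le\frac{1+O(1/\ln\Delta)}{\e\Delta}.\qedhere\]
\end{proof}

\section{Resampling inside the Interior}
Theorem~\ref{thm:block} allows $\Delta p$ to be large. With suitable events, one resampling then creates more violations than it removes.

\mtthm*
\begin{proof}
Let $b=\Delta/2$. Let $G$ be the $b$-blow-up of a path with $h\ge3$ vertices, with blocks $R_1,\dots,R_h$, and index the $n=bh$ events block by block. The variable of an edge $uv$ is a pair $(X_{u,v},X_{v,u})$ of independent uniform elements of $\mathbb Z_b$. Let
\[A_v=\Big\{\sum_{u\in\N(v)}X_{v,u}=0\Big\},\]
which has probability $1/b$. The graph $G$ is bipartite and has a $(\Delta,2)$-partition. So $H[G]$ is saturated, and Theorem~\ref{thm:block} gives the stated slack.

Initially the indicators of the events are independent with mean $1/b$. Resampling $A_v$ redraws the indicators of $v$ and of its neighbors independently, and leaves the others unchanged. Let $J_t$ be the index of the block of the $t$-th resampled event, with $J_t=h+1$ if the algorithm has already stopped.

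\textbf{Claim}: Condition on the first $t$ resampled events, and suppose that $J_t=j\le h$. Just after the $t$-th resampling, no event holds in a block before $R_{j-1}$. The indicators in $R_{j-1},R_{j+1},R_{j+2},\dots,R_h$ are independent with mean $1/b$, and are independent of those in $R_j$.

\textbf{Proof of the claim}: Suppose that it holds for $t$, and let $J_{t+1}=j'\le h$. Then $j'\ge j-1$. The selection of a given event of $R_{j'}$ is determined by the blocks up to $R_{j'}$, and it implies that no event holds before $R_{j'}$. The blocks from $R_{j'+2}$ on have index at least $j+1$. They are therefore independent of the blocks up to $R_{j'}$ and keep their law. The resampling redraws $R_{j'-1}$, $R_{j'+1}$ and one indicator of $R_{j'}$, which gives the claim for $t+1$. The same argument, applied to the initial sample, gives the case $t=1$. The claim is proved.

A block with independent indicators contains no violated event with probability $(1-1/b)^b\le3/8$. So for $2\le J_t\le h$, given the past, $J_{t+1}-J_t$ is stochastically dominated by the variable $\xi$ with
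\[\Pr(\xi=-1)=5/8,\qquad\Pr(\xi\ge i)=(3/8)^i\quad(i\ge1).\]
Since $\E\xi=-\frac58+\frac35<0$, there is an absolute $\theta\in(1,2)$ with $\E\theta^\xi\le1$.

If $J_t=1$, then $J_{t+1}\ge2+i$ has conditional probability at most $(3/8)^i$. So the conditional mean of $\theta^{J_{t+1}}$ is at most an absolute constant $c$. The same bound holds for $\E\theta^{J_1}$. Altogether $\E\theta^{J_{t+1}}\le\E\theta^{J_t}+c$, and
\[\Pr(J_t=h+1)\le ct\,\theta^{-h}.\]
With probability at least $\frac12$, the algorithm thus makes at least $\lfloor\theta^h/(2c)\rfloor$ resamplings, where $h=2n/\Delta$.
\end{proof}

\section{Hardness Results}
A reduction has to make \emph{every} system with the given probabilities avoidable, and not only the system it writes down. For this purpose we first find a boundary with a slight corner. We then sharpen the corner until it behaves as a logical gate, whichever events are placed on the bigraph.

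\subsection{A Boundary with a Corner}
\begin{definition}[Device]
A \emph{device} consists of a saturated bigraph $H$, a conforming system $\A$ that covers all assignments, and two events of positive probability called \emph{ports}. Its variables take finitely many values, with rational probabilities. The device \emph{tolerates} $(a,b)$ if $\Pr(\A)$ lies in $\I(H)$ after the entries of the two ports are multiplied by $a$ and $b$. It has \emph{type} $(\kappa,\kappa')$, where $\kappa,\kappa'>0$, if it tolerates $(1-t,1+\kappa t)$ and $(1+\kappa't,1-t)$ for all sufficiently small $t>0$.
\end{definition}

A corner corresponds to $\kappa\kappa'>1$. We obtain one from the $4$-cycle, where neighboring events must overlap once their probabilities exceed $\frac14$ \cite{HLLWX}. Quantitative overlap bounds for cycles appear in \cite{HLS}. We prove the form that we need.

\begin{lemma}\label{le:overlap}
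For $i\in\mathbb Z_4$, let $A_i$ be determined by $X_i$ and $X_{i+1}$ and have probability $p_i\ge\frac19$. Let $\omega=\Pr((A_1\cup A_3)\cap(A_2\cup A_4))$. Then $\sum_i\sqrt{p_i}\le2+144\,\omega$.
\end{lemma}
\begin{proof}
Let $g_j=\Pr(A_{j-1}\mid X_j)$ and $h_j=\Pr(A_j\mid X_j)$. By conditional independence, $\E[g_jh_j]=\Pr(A_{j-1}\cap A_j)\le\omega$. Split the range of $X_j$ into
\[O_j=\{\max(g_j,h_j)<\tfrac1{12}\},\qquad L_j=\{g_j\ge h_j\}\setminus O_j,\qquad R_j=\{g_j<h_j\}\setminus O_j,\]
and put $\mu=\sum_j\Pr(O_j)$. Let $p'_i$ be the probability of $A_i\cap\{X_i\in R_i,\ X_{i+1}\in L_{i+1}\}$. Then $\sqrt{p'_i}\le\frac12(\Pr(R_i)+\Pr(L_{i+1}))$, so $\sum_i\sqrt{p'_i}\le2-\mu/2$. Moreover,
\[\sum_i(p_i-p'_i)\le\sum_j\E\big[g_j1_{X_j\notin L_j}+h_j1_{X_j\notin R_j}\big]\le\mu/6+48\,\omega,\]
because the integrand is at most $\frac16$ on $O_j$ and equals $\min(g_j,h_j)\le12g_jh_j$ elsewhere. The lemma follows from $\sqrt{p_i}-\sqrt{p'_i}\le3(p_i-p'_i)$.
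\end{proof}

\begin{lemma}\label{le:wheel}
Some device has a type $(\kappa,\kappa')$ with $\kappa\kappa'>1$.
\end{lemma}
\begin{proof}
Take fair bits $X_1,\dots,X_4$. Let $A_i=\{X_i=1,X_{i+1}=0\}$ for $i\in\mathbb Z_4$, and let $A_*$ be the event that all four bits are equal. These events cover the space. Each maximal clique $\{A_*,A_{j-1},A_j\}$ shares $X_j$, so the bigraph is saturated. The ports are $A_1$ and $A_*$, of probabilities $\frac14$ and $\frac18$.

Suppose that $(1+\alpha,1+\beta)$ is not tolerated, where $|\alpha|,|\beta|\le\frac12$. After enlarging events, we have a conforming system that has exactly the modified probabilities and whose union has probability $1$. Define $\omega$ for this system as in Lemma~\ref{le:overlap}. Opposite events of the cycle are independent, so
\[\frac{1+\beta}8\ge1-\Big(\frac7{16}+\frac{3\alpha}{16}\Big)-\frac7{16}+\omega.\]
That is, $\beta\ge-\frac32\alpha+8\omega$. For $\alpha\ge0$, Lemma~\ref{le:overlap} gives $144\,\omega\ge(\sqrt{1+\alpha}-1)/2\ge\alpha/6$. Hence
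\[\beta\ge-\tfrac32\alpha+\tfrac1{108}\max\{\alpha,0\}.\]
So the device has type $(\kappa,\kappa')$ whenever $\kappa<\frac32$ and $\kappa'<\frac{108}{161}$. The product of these two bounds is $\frac{162}{161}>1$.
\end{proof}

\subsection{Sharpening the Corner}
Joining a device to its mirror image multiplies the two slopes.

\begin{lemma}\label{le:double}
If some device has type $(\kappa,\kappa')$ and $0<\kappa''<\kappa\kappa'$, then some device has type $(\kappa'',\kappa'')$.
\end{lemma}
\begin{proof}
Take two disjoint copies of the device, with second ports $B$ and $B'$ of probability $w$. Add a fair bit $Y$, and replace $B$ and $B'$ by $B\cap\{Y=0\}$ and $B'\cap\{Y=1\}$. The events still cover the space. The only new edge of the base graph is a bridge whose ends share $Y$, so the bigraph is saturated. The new ports are the two first ports.

By symmetry it suffices to show that $(1-t,1+\kappa''t)$ is tolerated for small $t$. Consider any conforming system obeying these bounds. Given $Y$, let $a(Y)w$ and $a'(Y)w$ be the probabilities of the two events that depend on $Y$. Then $\E a,\E a'\le\frac12$. Put $s=\kappa t$ and $t'=s/(1+2s)$. By Markov's inequality,
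\[\Pr(a>1+s)+\Pr(a'>1-t')<\frac1{2(1+s)}+\frac{1+2s}{2(1+s)}=1.\]
So with positive probability $a\le1+\kappa t$ and $a'\le1-t'$. Given such a value of $Y$, the two copies are independent. The first can be avoided because the original device tolerates $(1-t,1+\kappa t)$. The second can be avoided because that device tolerates $(1+\kappa't',1-t')$, and $\kappa't'\ge\kappa''t$ for small $t$.
\end{proof}

\begin{lemma}\label{le:gate}
For every integer $K\ge2$, some device tolerates both $(1-\frac1K,K)$ and $(K,1-\frac1K)$.
\end{lemma}
\begin{proof}
Lemmas~\ref{le:wheel} and~\ref{le:double} give a type $(\kappa,\kappa)$ with $\kappa>1$. Each further use of Lemma~\ref{le:double} can replace $\kappa$ by $\kappa^{3/2}$, so some device has type $(K^2,K^2)$. Fix a rational $t\in(0,1/K)$ for which it tolerates $(1-t,1+K^2t)$ and $(1+K^2t,1-t)$.

Split each port into two events on the same variables, carrying the fractions $1-Kt$ and $Kt$ of its probability. To do so, bundle an independent coin into one of its variables. Covering and saturation are preserved. Take the parts of fraction $Kt$ as the new ports.

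If their probabilities are multiplied by $1-\frac1K$ and $K$, the unions of the two parts have at most $1-t$ and $1+K^2t$ times the probabilities of the old ports. This is tolerated, and the other case is symmetric.
\end{proof}

Fix such a device with $K=1000$ and call it the \emph{gate}. For every $H$, the complement of $\I(H)$ is closed: Theorem~\ref{thm:discrete} leaves finitely many covering patterns, and for each of them the event probabilities depend continuously on a compact set of distributions. We can therefore fix a rational $\epsilon\in(0,10^{-5})$ such that the two tolerated vectors of the gate remain in its interior after multiplication by $1+\epsilon$.

Universal quantifiers need one more component. Let $\alpha=10^{-2}$ and $s=10^{-4}$. A \emph{selector} between variables $X$ and $X'$ has two private variables $Y,Y'$ and three events:
\begin{itemize}
\item $W$, depending on $(Y,Y')$, with probability bound $1-s$;
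\item $B$, depending on $(X,Y)$, and $B'$, depending on $(X',Y')$, each with bound $\alpha s$.
\end{itemize}
A selector can forbid any set $S$ of values of $X$ that has probability $\alpha$. Take $Y$ uniform on $[1/s]$, $W=\{Y\ne1\}$, $B=\{X\in S,Y=1\}$ and $B'=\emptyset$. It can do the same to $X'$ instead. The next lemma says that it cannot do much to both.

\begin{lemma}\label{le:selector}
Suppose that the events of a selector obey $1+\epsilon$ times their bounds. Then we can discard values of total probability at most $0.32$ from one of $X,X'$, and at most $0.0032$ from the other, so that the three events are avoided with positive probability given any remaining values.
\end{lemma}
\begin{proof}
We have $\Pr(W)\le1-s/2$ and $\Pr(B),\Pr(B')\le2\alpha s$. Regard $Y$ and $Y'$ as uniform on $[0,1]$, and choose a set $\Omega\subseteq\overline W$ of values of $(Y,Y')$ with probability $s/2$. Call a value of $Y$ or $Y'$ \emph{heavy} if $\Omega$ has conditional probability more than $\sqrt s$ given that value. Each of $Y,Y'$ is heavy with probability at most $\sqrt s/2$, so both are heavy with probability at most $s/4$. By symmetry we may assume that $\Omega'=\Omega\cap\{Y\text{ is not heavy}\}$ has probability at least $s/8$.

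Discard the values $x$ with $\Pr(B\mid X=x)\ge\sqrt s/16$ and the values $x'$ with $\Pr(B'\mid X'=x')\ge s/16$. By Markov's inequality, these have probability at most $32\alpha\sqrt s=0.0032$ and $32\alpha=0.32$. Condition on remaining values $x,x'$. Now $B$ depends only on $Y$, so $\Omega'\cap B$ has probability less than $\sqrt s\cdot\sqrt s/16=s/16$. Also $B'$ has probability less than $s/16$. Hence a part of $\Omega'$ of positive probability avoids both.
\end{proof}

\subsection{The Reduction}
\begin{definition}[Marked formula]
A \emph{marked formula} is a CNF formula with one to three literals per clause, together with disjoint pairs of \emph{marked} variables. Every variable occurs, at most twice positively and at most once negatively. A marked variable occurs exactly once, positively. The formula is \emph{robust} if, for every choice of one variable from each pair, it has a satisfying assignment in which the chosen variables are false.
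\end{definition}

\begin{lemma}\label{le:marked}
Robustness is $\Pi_2^p$-hard. For formulas without marked variables it is NP-hard.
\end{lemma}
\begin{proof}
Deciding $\forall\vec y\,\exists\vec z\,\psi$ for a 3-CNF $\psi$ is $\Pi_2^p$-hard \cite{Stock,Wrathall}, and it is NP-hard when $\vec y$ is empty. For each universal variable $y$, replace the literals $y$ and $\neg y$ by new variables $y_1$ and $y_0$. Add a marked pair $\hat y_0,\hat y_1$ and the clauses $\neg y_0\vee\hat y_0$ and $\neg y_1\vee\hat y_1$. The old clauses are monotone in $y_0,y_1$, so the result is robust exactly when the sentence is true.

As in \cite{Tovey}, replace each variable with $k\ge2$ occurrences by $k$ copies joined in a cycle of implications. Finally, negate the copies that have two negative occurrences.
\end{proof}

In the next lemma each gate places a load on one of its two ends, and a satisfying assignment tells us which. This step resembles the hardness proof for graph balancing \cite{EKS}.

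\begin{lemma}\label{le:reduction}
From a marked formula $\varphi$ one can compute in polynomial time a saturated bigraph $H$ of bounded dependency degree and a rational vector $\vec p$ such that:
\begin{enumerate}
\item if $\varphi$ is not robust, then $\vec p\notin\I(H)$;
\item if $\varphi$ is robust, then $(1+\epsilon)\vec p\in\I(H)$.
\end{enumerate}
If $\varphi$ has no marked variables, one also obtains a conforming system $\A$ with tables of bounded size and $\Pr(\A)=\vec p$, such that every assignment avoiding $\A$ restricts to a satisfying assignment of $\varphi$.
\end{lemma}
\begin{proof}
We first create the \emph{outer} variables. Each variable $z$ of $\varphi$ gets a Boolean variable $X_z$, which is true with probability $\alpha$ if $z$ is marked and $\frac23$ otherwise. Each clause $c$ gets a variable $X_c$, uniform on its literal occurrences.

For each occurrence $o$ of a variable $z$ in a clause $c$, take a fresh copy of the gate. Intersect its first port with $\{X_c=o\}$, and its second port with $\{X_z\text{ makes }o\text{ false}\}$. Call the probability of the added condition the \emph{weight} of the port. For each marked pair, put a selector between the two outer variables. This defines $H$, and $\vec p$ consists of the probabilities of the gate events and the bounds of the selector events. If there are no selectors, the gate events form $\A$.

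Each outer variable lies in at most three events, so the dependency degree is bounded. A clique inside one gate or one selector has a common variable. Events from different gates or selectors can share only an outer variable, and each event has at most one outer variable. So every other clique has a common outer variable, and $H$ is saturated.

\textbf{Part 1}: Consider an assignment avoiding all gate events. The original events of a gate cover the space, so its two added conditions cannot both hold. Thus in each clause $c$ the occurrence $X_c$ is true, and the values $X_z$ satisfy $\varphi$. This proves the statement about $\A$. If $\varphi$ is not robust, take a choice of marked variables that shows this, and let each selector forbid the value true for its chosen variable. The resulting system covers the space, so $\vec p\notin\I(H)$.

\textbf{Part 2}: Let $\varphi$ be robust. Consider an arbitrary system conforming with $H$, on arbitrary variables, with probabilities at most $(1+\epsilon)\vec p$. Apply Lemma~\ref{le:selector} to each selector, and choose from its pair the variable to which the bound $0.32$ applies. Take a satisfying assignment of $\varphi$ in which the chosen variables are false, and designate one true occurrence in each clause. In the gate of a designated occurrence call the second port \emph{low}. In every other gate call the first port low. The remaining ports are \emph{high}.

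Consider a port of weight $a$ whose probability in the original gate is $w$. Its event has probability at most $(1+\epsilon)aw$. Discard the values of its outer variable given which this probability exceeds $(1+\epsilon)(1-\frac1K)w$ if the port is low, or $(1+\epsilon)Kw$ if it is high. By Markov's inequality, a low port discards probability at most $\frac{1000}{999}a$ and a high port at most $0.001$. We add up the losses at each outer variable.

\textbf{Case 1}: a clause variable. One of its at most three ports is high, so the low ports have total weight at most $\frac23$. The loss is at most $\frac23\cdot\frac{1000}{999}+0.003<1$.

\textbf{Case 2}: an unmarked variable. Its low ports belong to true occurrences, which all have the same sign. There are at most two of weight $\frac13$, or one of weight $\frac23$. The bound of Case 1 applies.

\textbf{Case 3}: a chosen marked variable. It is false, so its port is high. The loss is at most $0.32+0.001<1$.

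\textbf{Case 4}: any other marked variable. Its port has weight $0.99$, so the loss is at most $0.0032+0.99\cdot\frac{1000}{999}<1$.

Hence with positive probability no outer variable takes a discarded value. Given such values, the gates and selectors depend on disjoint sets of variables. Each of them is avoided with positive probability, by the choice of $\epsilon$ and by Lemma~\ref{le:selector}. Thus $(1+\epsilon)\vec p\in\I(H)$.
\end{proof}

\searchthm*
\begin{proof}
Given a formula $\varphi$ without marked variables, run a polynomial-time algorithm for the task on the system $\A$ of Lemma~\ref{le:reduction}, and stop it at its time bound. If $\varphi$ is satisfiable, the promise holds, so the output satisfies $\varphi$. Otherwise no output does. By Lemma~\ref{le:marked} this gives $\mathrm P=\mathrm{NP}$, or $\mathrm{RP}=\mathrm{NP}$ if the algorithm is randomized.
\end{proof}

\decidethm*
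\begin{proof}
Hardness follows from Lemmas~\ref{le:marked} and~\ref{le:reduction}. For membership, bundle the variables with equal neighborhoods. Each event then has at most $k=2^\Delta$ variables, and $d_j\le\Delta+1$. Fix $\delta>0$ with $(1+\delta)^k\le1+\epsilon$, and an integer $L\ge(\Delta+1)^2/\delta$.

If $\vec p\notin\I(H)$, take the covering system of Theorem~\ref{thm:discrete}. For each variable, round the probabilities of its values down to multiples of $1/L$, and give the lost mass to a most likely value. No value gains more than a factor $1+\delta$. We obtain a system with a description of polynomial size and with probabilities at most $(1+\epsilon)\vec p$, in which every assignment lies in some event. If $(1+\epsilon)\vec p\in\I(H)$, no such system exists. The non-existence of such a system is a $\Pi_2^p$ statement.
\end{proof}

\end{document}
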